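\documentclass{amsart}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\newcommand\kk{\Bbbk}
\newcommand\bR{\mathbb{R}}
\newcommand\bC{\mathbb{C}}
\newcommand\bL{\mathbb{L}}
\newcommand\bD{\mathbb{D}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cV{\mathcal{V}}
\newcommand\Sig{\Sigma}
\newcommand\tSig{\tilde\Sigma}
\newcommand\Om{\Omega}
\newcommand\vph{\varphi}
\newcommand\ori{\mathrm{or}}
\newcommand\RG{\mathrm{R}\Gamma}
\DeclareMathOperator\Bun{Bun}
\DeclareMathOperator\Loc{Loc}
\DeclareMathOperator\QCoh{QCoh}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\SSu{SS}
\DeclareMathOperator\Av{Av}
\DeclareMathOperator\CT{CT}
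\DeclareMathOperator\Eis{Eis}
\DeclareMathOperator\coef{coef}
\DeclareMathOperator\ev{ev}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}

\begin{document}

\title{The tempered Langlands correspondence on a nonorientable surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{non-orientable surfaces, representation varieties, geometric Langlands correspondence, singular support}

\begin{abstract}
We prove the tempered Betti geometric Langlands correspondence for $GL_n$ on a compact non-orientable surface $\Sig$ of negative Euler characteristic. Quasi-coherent sheaves on the whole stack of local systems on $\Sig$, including its reducible and singular points, embed fully faithfully into sheaves with nilpotent singular support on the stack of real vector bundles on the oriented cover. In particular, Hitchin's moduli space of $\Sig$ is the spectrum of the endomorphism ring of the Whittaker sheaf. We also show that the Langlands functor is fully faithful on constructible nilpotent sheaves of bounded support. Perverse sheaves are not available on the real stack. We replace them by a microlocal theorem on averaging operators.
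\end{abstract}

\maketitle

\section{Introduction}

Let $\Sig$ be a compact non-orientable surface with a conformal structure. Suppose that its oriented cover $\tSig$ has genus $g\ge2$, and let $\tau$ be the deck transformation. Ho, Wilkin and Wu \cite{HWW} constructed Hitchin's moduli space of $\Sig$ and identified it with the representation variety of $\Gamma=\pi_1(\Sig)$. They also related it, by a local diffeomorphism, to an (A,B,A)-brane in the moduli space of $\tSig$. A main reason to study these spaces is electric-magnetic duality \cite{KW,Wu}, one mathematical form of which is the geometric Langlands correspondence.

On a Riemann surface, Hecke eigensheaves for irreducible $GL_n$-local systems were constructed in \cite{FGV,Ga}, following Drinfeld and Laumon \cite{La1}. The categorical correspondence was proved in \cite{GR}. Ben-Zvi and Nadler \cite{BN} proposed that its Betti form extends to unoriented surfaces. The automorphic side is then a category of sheaves on a \emph{real} algebraic stack. The proofs for Riemann surfaces rest on perverse sheaves or $D$-modules on the stack of bundles, and so do not carry over. For work in genus zero, see \cite{Ch}.

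In this paper, we treat $GL_n$ in every genus $g\ge2$. Fix an algebraically closed field $\kk$ of characteristic zero. Let $\Loc=[\Hom(\Gamma,GL_n)/GL_n]$ be the stack of rank $n$ local systems on $\Sig$ over $\kk$. Let $\Bun$ be the stack of rank $n$ holomorphic bundles on $\tSig$ with a real structure over $\tau$. Its cotangent vectors are Higgs fields. A complex of sheaves of $\kk$-vector spaces on $\Bun$ is \emph{nilpotent} if its singular support consists of nilpotent Higgs fields. Let $\cC$ be the category of such complexes.

Hecke operators give an action $\star$ of $\QCoh(\Loc)$ on $\cC$. The first Whittaker coefficient on $\cC$ is corepresented by a compact object $W$ (subsection~\ref{sec:nilp}). The \emph{Langlands functor} $\bL\colon\cC\to\QCoh(\Loc)$ is the right adjoint of $\cF\mapsto\cF\star W$. We call the subcategory generated under colimits by the Hecke translates of $W$ \emph{tempered}. On a Riemann surface this agrees with the usual notion \cite{FR}.

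\begin{thm}\label{thm:main}
Let $\Sig$ be a compact non-orientable surface of negative Euler characteristic and let $n\ge1$. Then\\
(1) the unit $\cO_{\Loc}\to\bL(W)$ is an isomorphism. Thus $\cF\mapsto\cF\star W$ is an equivalence from $\QCoh(\Loc)$ onto the tempered subcategory of $\cC$.\\
(2) $\End(W)$ is concentrated in degree zero and is the coordinate ring of the representation variety $\Hom(\Gamma,GL_n)/\!/GL_n$.\\
(3) every rank $n$ local system on $\Sig$ is the eigenvalue of a nilpotent Hecke eigensheaf whose first Whittaker coefficient is $\kk$.
\end{thm}

There is no genericity hypothesis. The theorem covers the reducible and singular points, which lie outside the smooth locus used in \cite{HWW}. For $\kk=\bC$, part~(2) recovers Hitchin's moduli space of $\Sig$ from a single sheaf on $\Bun$.

Our second theorem applies to non-tempered sheaves as well. A sheaf has \emph{bounded support} if its stalks vanish outside an open substack of finite type.

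\begin{thm}\label{thm:ff}
Under the same assumptions,\\
(1) $\bL$ is fully faithful on constructible nilpotent sheaves of bounded support.\\
(2) if a perfect complex $\cF$ is supported over finitely many points of the representation variety, then $\cF\star W$ is constructible and has bounded support.
\end{thm}

We do not prove the full conjecture of \cite{BN}, which identifies all of $\cC$ with ind-coherent sheaves having nilpotent singular support. On a Riemann surface, the passage from the tempered statement to the full one uses compatibility with Eisenstein series \cite{GR}. We do not address that compatibility here.

The paper has four further sections. Section~\ref{sec:auto} sets up the Hecke action. In Section~\ref{sec:micro}, we construct averaging operators that make every constructible sheaf nilpotent. In Section~\ref{sec:whit}, we study Whittaker coefficients and prove Theorem~\ref{thm:ff}. In Section~\ref{sec:comp}, we deduce Theorem~\ref{thm:main}.

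Several of our tools are real versions of known ones. The spectral action is due to Nadler and Yun \cite{NY}. Averaging operators come from \cite{FGV}, and Theorem~\ref{thm:av} plays the role of the vanishing theorem of \cite{Ga}, with a different proof. The Fourier transforms are Laumon's \cite{La1}, and the count in Lemma~\ref{lem:cs} is that of Ng\^o and Polo \cite{NP}. The complex analogue of Lemma~\ref{lem:ambi} is in \cite{FR,NT}. The proof of Theorem~\ref{thm:ff}(1) is a Rankin--Selberg unfolding, in the spirit of Lysenko \cite{Ly} and Beraldo \cite{Be}.

\section{The automorphic perspective}\label{sec:auto}

\subsection{Basic setup}\label{sec:setup}

A \emph{bundle} is a holomorphic bundle on $\tSig$ with an antilinear lift of $\tau$ whose square is the identity. Equivalently, it is a vector bundle on a real algebraic curve whose closed points are the points of $\Sig$, all with residue field $\bC$. The groups $\Hom$ and $\Ext^1$ are real vector spaces, $\Ext^2$ vanishes, and Serre duality holds with $H^1(\Om)=\bR$. We count degrees and lengths in points of $\Sig$. We normalize the degree so that $\cO\oplus\Om^{-1}\oplus\dots\oplus\Om^{1-n}$ has degree $0$, and write $\Bun^d$ for the substack of degree $d$.

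All functors are derived, and $\bD$ is Verdier duality. Constructible means semialgebraically constructible with finite-dimensional stalks. We use the microlocal theory of \cite{KS} on smooth charts; see \cite{RS} for unbounded complexes. The category $\cC$ is closed under limits and colimits, so its inclusion into all sheaves has a left adjoint $\Pi$. Our constructions commute with extension of $\kk$.

Let $\ori$ be the orientation local system of $\Sig$, and let $C_*(\Sig,-)=\RG(\Sig,-\otimes\ori)[2]$ be homology. We use the same notation on $\Sig^d$. The universal local system on $\Sig\times\Loc$ is $\cE$.

The group $\Gamma$ has generators $\gamma_0,\dots,\gamma_g$ and the single relation $\gamma_0^2\cdots\gamma_g^2=1$. The scheme $\Hom(\Gamma,GL_n)$ has pure dimension $gn^2$. It has two irreducible components, except that there are three when $n=g=2$ (\cite{BC}; see also \cite[\S1.1]{LR}). It is therefore a complete intersection, and $\Loc$ has no derived structure. Two components pass through the generic diagonal representations with $\det(\gamma_0\cdots\gamma_g)=\pm1$. The exceptional one is given by $\operatorname{tr}\gamma_i=0$. Thus every component contains diagonal representations.

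\subsection{Hecke operators}

For a sheaf $F$ on $\Bun$, let $H^dF$ be the sheaf on $\Bun\times\Sig^d$ whose stalk at $(M,x_1,\dots,x_d)$ is the cohomology of $F(M^d)$ over the space of chains
\[ M=M^0\subset M^1\subset\dots\subset M^d,\qquad M^i/M^{i-1}\text{ of length one at }x_i. \]
Locally on $\Bun\times\Sig^{(d)}$, this space is the product of a chart of $\Bun$ with the usual complex space of chains. So Springer theory applies and makes $H^dF$ equivariant under $S_d$. Taking invariants under $S_m\subset S_d$ replaces the first $m$ steps by a single inclusion of colength $m$, with constant coefficients.

A covector to $\Sig^{(m)}$ at a divisor $D$ is an element $\eta\in H^0(\Om|_D)$.

\begin{lem}\label{lem:ss}
Push $H^dF$ forward to $\Bun\times\Sig^{(m)}\times\Sig^{d-m}$ and take $S_m$-invariants. Let $\vph$ and $(D,\eta)$ be the first two components of a covector in its singular support. Then $\vph$ has the characteristic polynomial of a covector in $\SSu(F)$, and $\det(\eta-\vph)=0$ on $D$.
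\end{lem}

\begin{proof}
Treating the other points as parameters, we may assume $d=m$. The stack of inclusions $M\subset M'$ is smooth over $M'$ and proper over $(M,D)$. So $(\vph,\eta)$ has the same pull-back as some $\vph'\in\SSu(F)$. Infinitesimal modifications at a general point show that $\vph=\vph'$ there.

With $M'$ fixed, the tangent space is $\Hom(M,M'/M)$. For a suitable sign convention, our covector restricts to $u\mapsto\operatorname{Res}\operatorname{tr}((\vph-\eta)u)$. This vanishes only if $(\vph-\eta)M'\subset M\otimes\Om$ near $D$. Now take determinants.
\end{proof}

\begin{pro}
There is an action of $\QCoh(\Loc)$ on $\cC$ under which $\cE^{\boxtimes d}$ acts by $H^d$, compatibly with $S_d$.
\end{pro}

\begin{proof}
We check that the construction of \cite{NY} applies. The fusion product of Satake kernels \cite{MV} is local on powers of $\Sig$, and does not depend on whether a local coordinate or its conjugate is used. The kernel of $H^1$ is a global object of the resulting tensor category. Locally it is the standard representation, up to a shift that is absorbed by shifting the components $\Bun^d$. It therefore determines Hecke functors for $\operatorname{Rep}(GL_n^I)$, functorially in the finite set $I$. The determinant acts by the translation $M\mapsto M(x)$, up to a shift and a sign character.

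By Lemma~\ref{lem:ss} with $m=1$, these functors preserve $\cC$ and are locally constant along $\Sig^I$ on $\cC$. For any homotopy type $\Sig$, such a system of functors is the same as an action of $\QCoh(\Loc)$; see \cite[Theorem~X.1.1]{FS}.
\end{proof}

\section{The microlocal perspective}\label{sec:micro}

\subsection{Averaging operators}

For a local system $\cG$ on $\Sig$, define an operator on all sheaves on $\Bun$ by
\[ \Av^d_\cG F=C_*(\Sig^d,\cG^{\boxtimes d}\otimes H^dF)^{S_d}. \]
It preserves constructibility and bounded support. On $\cC$ it is the action of $\Sym^dC_*(\Sig,\cG\otimes\cE)$.

Let $\sigma=\bigoplus E_i^{\oplus a_i}$ be a semisimple local system of rank $n$, where the $E_i$ are distinct and irreducible of rank $n_i$. Suppose we are given local systems $X_i$ such that
\begin{itemize}
\item[$(*)$] $X_i$ has no nonzero quotient of rank $\le n$, and its only irreducible subsystem of rank $\le n$ is a single copy of $E_i$.
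\end{itemize}
Put $\cG=\bigoplus X_i^\vee\otimes\kk^{a_i}$ and $d=e\sum a_i$. Let $T_e$ be the summand of $\Av^d_\cG$ on which each $GL_{a_i}$ acts by $\det^e$. On $\cC$ it is the action of
\begin{equation}\label{eq:T}
\bigotimes_i S_{(e^{a_i})}\,C_*(\Sig,X_i^\vee\otimes\cE),
\end{equation}
where $S_\lambda$ is the Schur functor and $(e^a)$ has $a$ rows of length $e$.

\begin{thm}\label{thm:av}
If $e$ exceeds a constant depending only on $n$, $g$ and the rank of $\cG$, then the $n$-th power of $T_e$ sends every constructible sheaf to a nilpotent sheaf.
\end{thm}

\begin{proof}
Let $\Lambda_j$ be the closed set of Higgs fields whose characteristic polynomial $\det(u-\vph)$ is divisible by $u^j$. Let $F$ be constructible with $\SSu(F)\subset\Lambda_j$ and $j<n$. By Lemma~\ref{lem:ss}, $\SSu(T_eF)\subset\Lambda_j$. It suffices to show that $\SSu(T_eF)\subset\Lambda_{j+1}$. Suppose not.

1. We pass to a sheaf on $\Sig^d$. Work in a smooth chart of $\Bun$. The set $\Lambda$ of those $\vph$ such that $(\vph;x,0)\in\SSu(H^dF)$ for some $x\in\Sig^d$ is closed and isotropic, and contains $\SSu(T_eF)$. Choose a general point $\vph_0$ of $\SSu(T_eF)\setminus\Lambda_{j+1}$, lying over $y_0$. Near $\vph_0$, the set $\Lambda$ is a smooth Lagrangian.

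Choose a polynomial $f$ with $f(y_0)=0$ and $df(y_0)=\vph_0$, such that the graph of $df$ is transverse to $\Lambda$ at $\vph_0$. Then $\RG_{f\ge0}(T_eF)_{y_0}\ne0$ by \cite[\S7.5]{KS}. Near $\{y_0\}\times\Sig^d$, the sheaf $\RG_{f\ge0}(H^dF)|_{f=0}$ is supported on $\{y_0\}\times\Sig^d$. It is thus an equivariant constructible sheaf $\Theta$ on $\Sig^d$. By proper base change,
\begin{equation}\label{eq:occurs}
\det{}^e\text{ occurs in }C_*(\Sig^d,\cG^{\boxtimes d}\otimes\Theta)^{S_d}.
\end{equation}

2. We bound the singular support of $\Theta$. Let $a\ne0$ be the coefficient of $u^j$ in $\det(u-\vph_0)$. It has $(n-j)(g-1)$ zeros. Let $\Theta_m$ be the $S_m$-invariant push-forward of $\Theta$ to $\Sig^{(m)}\times\Sig^{d-m}$. We claim that its covectors satisfy
\begin{equation}\label{eq:est}
a\,\eta^j=0\quad\text{on }D.
\end{equation}
Apply \cite[Theorem~6.4.1]{KS} to the graph of $f$. It gives covectors $(\vph_\nu;D_\nu,\eta_\nu)$ as in Lemma~\ref{lem:ss} and numbers $c_\nu>0$ such that
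\[ \vph_\nu\to\vph_0,\qquad D_\nu\to D,\qquad\eta_\nu\to0,\qquad c_\nu\eta_\nu\to\eta. \]
Since $\vph_\nu\in\Lambda_j$, we have $\eta_\nu^j(a+o(1))=0$ on $D_\nu$. Multiplying by $c_\nu^j$ and passing to the limit gives \eqref{eq:est}.

3. Stratify $\Sig$ by the zeros of $a$. The case $m=1$ of \eqref{eq:est} shows that $\Theta$ is constructible for the product stratification. This stratification is complex in local coordinates, so we may take perverse cohomology on $\Sig^d$. Every simple equivariant constituent of $\Theta$ satisfies \eqref{eq:est}, and one of them satisfies \eqref{eq:occurs}. We replace $\Theta$ by that constituent. By Clifford theory, up to shift,
\[ \Theta=\operatorname{Ind}_{\prod S_{d_t}}^{S_d}\ \boxtimes_t\big(L_t^{\boxtimes d_t}\otimes S^{\lambda_t}\big). \]
Here the $L_t[1]$ are distinct simple perverse sheaves on $\Sig$, and $S^{\lambda_t}$ is the irreducible representation of $S_{d_t}$ with partition $\lambda_t$. The complex in \eqref{eq:occurs} becomes
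\[ \bigotimes_tS_{\lambda_t}(V_t),\qquad V_t=C_*(\Sig,\cG\otimes L_t). \]
Each $L_t$ is either $\delta_x[-1]$ for a zero $x$ of $a$, or the middle extension of an irreducible local system, say of rank $b_t$.

Suppose $L_t=\delta_x[-1]$, and let $\lambda_t$ have $m$ rows. Then $\Theta_m$ has a summand supported at $D=mx$. So every $\eta$ occurs there, and \eqref{eq:est} gives $m\le\operatorname{ord}_xa$.

For the other types, let $m_t$ be the number of boxes in the first $b_t$ columns of $\lambda_t$. We claim that
\begin{equation}\label{eq:boxes}
\textstyle\sum_tm_t\le j.
\end{equation}
Otherwise, put $m=j+1$ and let $x$ be a general point with local coordinate $\zeta$. By Schur--Weyl duality, $\Theta$ has a stalk at a point $(x,\dots,x,\dots)$ that contains the sign representation of $S_m$. The vanishing cycles of $\operatorname{Re}\sum_{i\le m}\zeta_i^2$ on $\bC^m$ form the sign representation. Hence $\SSu(\Theta_m)$ contains the differential of this function at $D=mx$, which is $\eta=2\zeta\,d\zeta$. But $\zeta^j\ne0$ on $mx$, contradicting \eqref{eq:est}.

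4. We count tensor factors. For $L_t=\delta_x[-1]$, the space $V_t$ is odd, so the rows of $\lambda_t$ have length at most $\operatorname{rank}\cG$. These types contribute a bounded number of factors.

By \eqref{eq:boxes}, there are at most $j$ other types, each $\lambda_t$ has at most $j$ rows, and either $d_t\le j$ or $b_t\le j$. If $b_t\le j$, then $(*)$ shows that $H_2(V_t)=0$. It also shows that $H_0(V_t)=\kk^{a_i}$ if $L_t=E_i$, and that $H_0(V_t)=0$ otherwise. The Euler characteristic bounds the dimension of $H_1(V_t)$. In $S_{\lambda_t}(V_t)$, each row contains at most $\dim H_1(V_t)$ odd vectors.

So there is a constant $C$ with the following property. All but at most $C$ of the $d$ factors lie in representations $S_{\mu_i}(\kk^{a_i})$, where $\mu_i\subset\lambda_t$ and $L_t=E_i$. For $\det^e$ to occur, every $\mu_i$ must have $a_i$ rows of length at least $e-C$. If $e\ge C+n$, this gives $\sum m_t\ge\sum a_in_i=n>j$, contradicting \eqref{eq:boxes}.
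\end{proof}

\subsection{Operators attached to a point of the representation variety}

The \emph{fibre over $\sigma$} is the closed substack of local systems with semisimplification $\sigma$. Its only closed point is $\sigma$.

\begin{cor}\label{cor:T}
For each semisimple $\sigma$, there are summands $T_\sigma$ and $T'_\sigma$ of averaging operators that send constructible sheaves to nilpotent sheaves. They act on $\cC$ by perfect complexes in degrees $\le0$, denoted by the same letters. The support of $T_\sigma$ is the fibre over $\sigma$, and the support of $T'_\sigma$ is the point $\sigma$. For $T$ either of them and $F$ constructible, $TF=T\star\Pi F$.
\end{cor}

\begin{proof}
Fix an irreducible local system $B$ of rank $>n$. Let $I_i$ be a local system with socle $E_i$ and with constituents among the $E_j$. Form the universal extension
\[ 0\to I_i\to X_i\to B\otimes\Ext^1(B,I_i)\to0. \]
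Poincar\'e duality gives $\Ext^2(B,-)=0$ on subsystems of $I_i$. So for every irreducible quotient $S$ of $I_i$, the map $\Ext^1(B,I_i)\to\Ext^1(B,S)$ is onto. Its target is nonzero because $\chi(\Sig)<0$. Hence $I_i\to S$ does not extend to $X_i$, and $(*)$ holds.

At a local system $E$ of rank $n$, the complex $C_*(\Sig,X_i^\vee\otimes E)$ has $H_2=0$ and $H_0=\Hom(E,I_i)^*$. So for large $e$, the support of \eqref{eq:T} is the locus where $\dim\Hom(E,I_i)\ge a_i$ for all $i$. These inequalities force $E$ to lie in the fibre over $\sigma$.

If $I_i=E_i$, they force $E\cong\sigma$. If $I_i$ is the injective hull of $E_i$ over the finite-dimensional algebra $\kk[\Gamma]/(\operatorname{Ann}\sigma)^n$, they hold on the whole fibre. We take $T'_\sigma$ and $T_\sigma$ to be $T_e^n$ for these two choices.

The right adjoint of $T$ is given by the opposite Hecke modifications, which also preserve $\cC$. So $\Pi T=T\Pi$, and the last statement follows.
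\end{proof}

\section{The Whittaker perspective}\label{sec:whit}

\subsection{Fourier transforms}

Let $\cV=[V_1/V_0]$ be the stack attached to a map of real vector bundles, and let $\cV^\vee\subset V_1^*$ be the kernel of the transpose. A sheaf on $\cV$ is a $V_0$-invariant sheaf on $V_1$. So the Fourier--Sato transform $\hat X(\xi)=\RG_c(\{\xi\ge0\},X)$ is an equivalence between conic sheaves on $\cV$ and on $\cV^\vee$. It commutes with duality up to a shift and a twist, and it transforms singular supports by the standard symplectic isomorphism \cite[\S3.7, \S5.5]{KS}.

We apply this to the stack of extensions of a coherent sheaf $Q$ by a line bundle $L$, whose dual is $\Hom(L\otimes\Om^{-1},Q)$. Scalar automorphisms of $Q$ make all our sheaves conic and invariant under $-1$. The Plancherel formula then reads
\[ \RG_c(\cV,X\otimes X')=\RG_c(\cV^\vee,\hat X\otimes\hat X'\otimes\ori_\cV)[\dim\cV]. \]

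Let $\Bun'=\Bun'_n$ be the smooth stack of pairs $(M,s)$, where $s$ is a nonzero section of $M$. Let $\rho\colon\Bun'\to\Bun$ be the projection. For a tuple $D=(D_1,\dots,D_n)$ of effective divisors, put $L_i=\Om^{1-i}(D_1+\dots+D_i)$. Let $N_D$ be the stack of bundles with a flag of subbundles such that $M_i/M_{i-1}=L_i$. The canonical section of $L_1$ defines $z_D\colon N_D\to\Bun'$.

The canonical map $t_{i+1}\colon L_i\to L_{i+1}\otimes\Om$ turns the class of $M_{i+1}/M_{i-1}$ into a real number $\ev_i$. Let $\psi_D$ be the constant sheaf on the closed subset where all $\ev_i\ge0$, and put
\[ P_D=z_{D!}\psi_D,\qquad c_D(X)=\RG_c(\Bun',P_D\otimes X). \]
We write $c=c_0$. Call $D$ \emph{simple} if $D_1=\dots=D_{n-1}=0$ and $D_n$ has no multiple points.

For $0<r<n$, the stack of triples $s\in N\subset M$, with $N$ a subbundle of rank $r$, maps to $\Bun'$ and to $\Bun'_r\times\Bun_{n-r}$. Pull-back and $!$-push-forward define a functor $\CT_r$ from the first stack to the second, and a functor $\Eis_r$ in the other direction. A sheaf on $\Bun'$ is \emph{degenerate} if it lies in the subcategory generated under colimits by the images of the $\Eis_r$.

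\begin{lem}\label{lem:fourier}
(1) $X$ is degenerate if and only if $c_D(X)=0$ for all $D$.\\
(2) $\CT_rP_D=0$. Also $c_{D'}(P_D)$ is one-dimensional if $D'=D$ and zero otherwise.\\
(3) In the family of simple $D$ of given degree, the functor $X\mapsto c_D(X)$ is a composite of Fourier transforms and restrictions to open substacks.
\end{lem}

\begin{proof}
Stratify $\Bun'$ by the degree of the divisor $D_1$ of $s$. A stratum is the stack of extensions of a bundle $Q$ by $L_1$. The Fourier transform gives a sheaf on pairs $(Q,t_2\colon L_1\otimes\Om^{-1}\to Q)$. Split off the locus $t_2=0$, and on its complement repeat with $(Q,t_2)$ in place of $(M,s)$.

At the end we reach the sheaf $D\mapsto c_D(X)$, and $P_D$ corresponds to a skyscraper. The loci $t_{r+1}=0$ contribute degenerate sheaves. This proves (3), the second half of (2), and the ``if'' part of (1).

It remains to show that $c_D\Eis_r=0$, which is equivalent to $\CT_rP_D=0$. Let $i$ be maximal with $M_i\subset N$. The group $\Ext^1(M/N,M_i)$ acts on $M$ without changing $N$, $M/N$, $M_i$ or $M/M_i$. It changes only $\ev_i$, and does so through the map
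\[ \Ext^1(M/N,M_i)\to\Ext^1(L_{i+1},L_i)\to\bR. \]
This map is onto because $L_{i+1}$ injects into $M/N$. A closed half-space has no compactly supported cohomology, so the coefficient vanishes.
\end{proof}

\begin{lem}\label{lem:blocks}
The complex $\RG_c(\Bun',X\otimes X')$ has a filtration with $n$ graded pieces $B_1,\dots,B_n$. The top piece $B(X,X')=B_n$ vanishes if $X$ is degenerate. For $r<n$, the piece $B_r$ is filtered by the complexes
\[ B(\CT_rX,\CT_rX'\otimes o)[u], \]
one for each degree of $N$. Here $B$ is formed in rank $r$ and integrated over $Q\in\Bun_{n-r}$, and $u$ and $o$ are the dimension and orientation sheaf of the stack of extensions of $Q$ by $N$.
\end{lem}

\begin{proof}
We repeat the previous construction without stratifying. Extend $X$ by zero to the stack of coherent sheaves with an injective section. After $r$ Fourier transforms, we have a sheaf on pairs $(\cM,t\colon\Om^{-r}\to\cM)$, where $\cM$ is coherent of rank $n-r$. Its stalk is $\RG_c$ of $X$ over the bundles $M$ with a flag of subsheaves such that
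\[ M_i/M_{i-1}=\Om^{1-i},\qquad M/M_r=\cM,\qquad\ev_1,\dots,\ev_r\ge0, \]
where $\ev_r$ is defined by $t$. The closed locus where $t$ lands in the torsion of $\cM$ contributes $B_r$ to the Plancherel formula. On its complement $t$ is injective, and we continue. For $r=n$, the last argument of Lemma~\ref{lem:fourier} shows that the stalks vanish for degenerate $X$.

For $r<n$, stratify by the length of the torsion $T\subset\cM$. Put $Q=\cM/T$, and let $N$ be the saturation of $M_r$. The inequalities involve only $N$. Passing from extensions of $Q$ by $M_r$ to extensions of $Q$ by $N$ identifies our stalk with the top stalk of $\CT_rX$ in rank $r$, shifted by $-\dim\Hom(Q,T)$.

This shift occurs once for $X$ and once for $X'$. The opposite shift occurs once from the automorphisms $\Hom(Q,T)$ of $\cM$ and once from the Plancherel formula. The four orientation twists cancel as well.
\end{proof}

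\subsection{Hecke translates of the first coefficient}

Let $Z^d$ be the stack of chains $M^0\subset\dots\subset M^d$ with $M^0$ of degree $0$, together with a nonzero section of $M^0$. The projection $p\colon Z^d\to\Bun'^{\,0}\times\Sig^d$ is smooth and proper, and $q\colon Z^d\to\Bun'^{\,d}$ is proper.

By Lemma~\ref{lem:fourier}(3), $c$ commutes with duality and has both adjoints. They send $\kk$ to a shift $P$ of $P_0$ and to a sheaf $P_*$. The cone of $P\to P_*$ is killed by $c$, so it is degenerate. For $X$ on $\Bun'^{\,d}$ and an equivariant sheaf $\cV$ on $\Sig^d$, put
\[ \Psi X=c(p_*q^*X),\qquad\Phi\cV=\big(q_*p^!(P\boxtimes\cV)\big)^{S_d}. \]
Define $\Phi_*$ in the same way using $P_*$. On constructible sheaves, $\Phi_*$ is right adjoint to $\Psi$. The right adjoint $\Psi'$ of $\Phi$ is $c(p_*q^!-)$, up to a shift and a twist. It is therefore Verdier dual to $\Psi$.

A tuple $D$ assigns to each point of $\Sig$ a partition with at most $n$ parts, namely the multiplicities of the divisors $D_1+\dots+D_i$. If $x\in\Sig^d$ has the same total multiplicities, we write $D\vdash x$. The partitions then define an irreducible representation $S^D$ of the stabilizer $S_x\subset S_d$.

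\begin{lem}\label{lem:cs}
(1) Up to shifts of the summands, $q_*p^*(P_0\boxtimes\delta_x)\cong\bigoplus_{D\vdash x}S^D\otimes P_D$. Hence $(\Psi X)_x\cong\bigoplus_{D\vdash x}S^D\otimes c_D(X)$. Over distinct points, $\Psi X$ is the family of coefficients with simple $D$.\\
(2) If $Y$ is degenerate, so is $q_*p^*(Y\boxtimes\cV)$.
\end{lem}

\begin{proof}
Consider one step $M\subset M'$ at a point $y$. A flag on $M$ induces one on $M'$, with a single $L_i$ replaced by $L_i(y)$. Given $M'$, the choices of $M$ form a space $\bC^{n-i}$.

If $t_{i+1}$ acquires a pole at $y$, then $\ev_i(M)$ is a nonconstant affine function on this space, while the other $\ev_l$ are constant. So $\psi_D$ pushes forward to zero. Otherwise the new flag has some type $D'$, and $\ev(M)=\ev(M')$. So $\psi_D$ pushes forward to $\psi_{D'}[-2(n-i)]$. Over distinct points only $i=n$ survives, which gives the last claim of (1).

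After $d$ steps, the push-forward to $N_D$ is an extension of copies of $\psi_D$. They all lie in the same degree, and they are indexed by standard tableaux, so there are $\dim S^D$ of them. On the other hand, the $S^D$-isotypic part of the Hecke kernel is the intersection complex of the Schubert variety of type $D$. This variety meets each fibre over $N_D$ in a single point \cite[\S3]{MV}, so it contributes $S^D\otimes\psi_D$. Comparing stalk dimensions shows that no other isotypic part contributes. This proves (1).

For (2), reverse the roles of $M$ and $M'$. The fibres are now $\bC^{i-1}$, and $\ev_{i-1}(M')$ is nonconstant on them when $t_i$ acquires a pole. So each coefficient of the modified sheaf is an extension of coefficients of the original one.
\end{proof}

\begin{lem}\label{lem:idem}
If $X$ is constructible, then $\Psi\Phi\Psi X\cong\Psi X$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cs}(2), $\Psi\Phi\cong\Psi\Phi_*$. The unit of adjunction makes $\Psi X$ a direct summand of $\Psi\Phi_*\Psi X$. So it suffices to compare the total dimensions of the stalks. By Lemmas~\ref{lem:fourier}(2) and \ref{lem:cs}(1), $c_D(\Phi\cV)$ is a shift of $(\cV_x\otimes S^D)^{S_x}$. For $\cV=\Psi X$, this is a shift of $c_D(X)$. Now apply Lemma~\ref{lem:cs}(1) once more.
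\end{proof}

\subsection{Nilpotent sheaves}\label{sec:nilp}

Let $\omega_\rho$ be the relative dualizing complex of $\rho$. It is the orientation sheaf of $\RG(M)$, shifted by $h=\chi(M)=2\deg M+\text{const}$.

\begin{lem}\label{lem:ambi}
If $F\in\cC$, the cone $Y$ of $\rho^*F\otimes\omega_\rho\to\rho^!F$ satisfies $\Psi'Y=0$ in every degree $d\ge0$. In particular, $c(Y)=0$.
\end{lem}

\begin{proof}
A covector at $(M,s)$ is a map $\vph\colon M\to(M/\cO s)\otimes\Om$. Its value at a point $x$ is given by pairing it with infinitesimal modifications at $x$. Call it \emph{cyclic at $x$} if $s,\vph s,\dots,\vph^{n-1}s$ form a basis of $M_x$. This does not depend on the lift of $\vph(x)$ to an endomorphism.

By \cite[Corollary~6.4.4]{KS}, each point of $\SSu(Y)$ is a limit of pull-backs of covectors $\vph_\nu\in\SSu(F)$ whose norms tend to infinity. Their base points may be displaced by $o(1/|\vph_\nu|)$, which does not affect the limits of the values.

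Suppose the limit is cyclic at $x$, and hence at all nearby points. A matrix with a cyclic vector $s$ is a continuous function of $s$, of its reduction modulo $s$, and of its characteristic polynomial. Since the $\vph_\nu$ are nilpotent, their values at each point near $x$ stay bounded. Finitely many such values control the norm, which is a contradiction. So no covector in $\SSu(Y)$ is cyclic at any point.

Values at points other than the $x_i$ are defined on $Z^d$ too, and are preserved by $p$ and $q$. The estimates for $q^!$ and for the proper map $p$ \cite[Corollary~6.4.4, Proposition~5.4.4]{KS} show that $p_*q^!Y$ has no cyclic covector either.

Finally, suppose that $c$ does not kill a sheaf. Following the singular support back through the Fourier transforms gives a covector with $\vph(M_i)\subset M_{i+1}\otimes\Om$ that induces the maps $t_{i+1}$. Such a covector is cyclic everywhere.
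\end{proof}

The \emph{first Whittaker coefficient} of $F\in\cC$ is $\coef(F)=c(\rho^*F)$. It commutes with colimits. By Lemma~\ref{lem:ambi}, it equals $\Hom(\cP,F)$, where $\cP$ is a shift of $\rho_!P_0$. The sheaf $\cP$ is constructible and has bounded support. So $W=\Pi\cP$ is compact and corepresents $\coef$.

It follows that $\bL$ is continuous and $\QCoh(\Loc)$-linear, and that
\[ \coef(H^dF)=\RG(\Loc,\cE^{\boxtimes d}\otimes\bL F). \]
By base change and Lemma~\ref{lem:ambi}, there are natural isomorphisms, up to a shift depending only on $d$,
\begin{equation}\label{eq:psi}
\Psi'\rho^!F\cong\coef(H^dF)\otimes\ori^{\boxtimes d}\cong\Psi(\rho^*F\otimes\omega_\rho).
\end{equation}
These sheaves are locally constant on $\Sig^d$.

\subsection{Full faithfulness}

We now prove Theorem~\ref{thm:ff}.

\begin{proof}
For part (2), Corollary~\ref{cor:T} shows that $T_\sigma\star W=T_\sigma\cP$ is constructible of bounded support. The twists of $T_\sigma$ by representations of $GL_n$ are compact generators for the complexes supported on the fibre over $\sigma$. So they generate the perfect ones under cones and summands.

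For part (1), let $F,F'$ be constructible and nilpotent of bounded support. We may assume they have the same degree $d_0$. Fix $y\in\Sig$ and put $\delta=\det\cE_y$. Let $F_m=\delta^{-m}\star F$, normalized to be the translate of $F$ by $\cO(my)$. It has degree $d=d_0+nm$. Define $F'_m$ likewise, and put $X=\rho^*F_m\otimes\omega_\rho$. The counit $\alpha\colon\Phi\Psi'X\to X$ gives maps
\begin{equation}\label{eq:two}
\Hom(F,F')\to\Hom(X,\rho^!F'_m)\to\Hom(\Psi'X,\Psi'\rho^!F'_m).
\end{equation}
By Lemma~\ref{lem:ambi} and \eqref{eq:psi}, the composite is the map induced by the functor $F\mapsto\coef(H^dF_m)$. We show that it is an isomorphism in degrees $\le2m-O(1)$.

1. For large $m$, the map $\rho$ is a punctured vector bundle of rank $h$ over the support of $F_m$. The complexes $\Hom(F\otimes o,F')$, with $o$ a local system of rank one, are bounded below. So the first map in \eqref{eq:two} is an isomorphism in degrees $\le h-O(1)$.

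2. The cone $Y$ of $\alpha$ is degenerate. Indeed, by \eqref{eq:psi} and Lemma~\ref{lem:idem}, $\Psi(\alpha)$ is a map between locally constant complexes of the same finite total rank. The map $\Psi'(\alpha)$ is split surjective by adjunction. Over distinct points, $\Psi$ commutes with duality by Lemmas~\ref{lem:fourier}(3) and \ref{lem:cs}(1). So it agrees there with $\Psi'$, up to a shift and a twist.

Thus $\Psi(\alpha)$ is an isomorphism over distinct points, and hence everywhere. Lemma~\ref{lem:cs}(1) now gives $c_D(Y)=0$ for all $D$. Moreover $\CT_r\Phi=0$, so $\CT_rY=\CT_rX$.

3. Put $G=\bD F'$ and $G_m=\bD F'_m$. The complex $\Hom(Y,\rho^!F'_m)$ is dual to $\RG_c(Y\otimes\rho^*G_m)$. We show that the latter lies in degrees $\le-2m+O(1)$.

For a composition $\kappa=(r,\dots)$ of $n$ with at least two parts, let $\CT_\kappa$ be the $!$-constant term functor on $\Bun$. Since $F$ has bounded support, $\CT_\kappa F$ vanishes unless the partial sums of the degrees are bounded above. It also has bounded support in each multidegree.

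The dual of $\CT_\kappa G$ is the $*$-constant term of $F'$, which equals its $!$-constant term for the opposite parabolic \cite{DG}. This equality holds for the real stack too: it is hyperbolic localization \cite{Br} for the contracting action of $\bR_{>0}$, in an equivariant chart at a split bundle. So $\CT_\kappa G$ vanishes unless the partial sums are bounded below. Only finitely many multidegrees remain.

For each of them, with $u$ and $o$ as in Lemma~\ref{lem:blocks}, consider
\[ R_\kappa=\RG_c\big(\Bun'_r\times\cdots,\ \rho^*(\CT_\kappa F_m\otimes\CT_\kappa G_m\otimes o)\big)[u]. \]
We absorb the orientation sheaf in $\omega_\rho$ into $o$. Only the space of sections of the first bundle grows with $m$, and its dimension is $2rm+O(1)$. So $R_\kappa$ lies in degrees $\le2rm+O(1)$.

Let $B_\kappa$ be the top piece of $R_\kappa$ given by Lemma~\ref{lem:blocks} in rank $r$. The other pieces are filtered by the $B_{\kappa'}$ in which $\kappa'$ has a smaller first part. By induction on $r$, the complex $B_\kappa$ lies in degrees $\le2rm+O(1)$.

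By step 2 and Lemma~\ref{lem:blocks}, $\RG_c(Y\otimes\rho^*G_m)$ is filtered by the complexes $B_{(r,n-r)}[h]$ with $r<n$. Since $h=2nm+O(1)$, the bound follows. This proves the claim about \eqref{eq:two}.

4. We pass to the limit in $m$. The functor $\cF\mapsto\RG(\Loc,\cE^{\boxtimes d}\otimes\delta^{-m}\otimes\cF)$, with values in equivariant local systems on $\Sig^d$, has a left adjoint. The resulting comonad $\cK_m$ has the kernel
\[ \Sym^dC_*(\Sig,\cE_1^\vee\otimes\cE_2)\otimes\delta_1^m\otimes\delta_2^{-m}\qquad\text{on }\Loc\times\Loc. \]
The target of \eqref{eq:two} is $\Hom(\cK_m\bL F,\bL F')$.

The symmetric algebra of $C_*(\Sig,\cE_1^\vee\otimes\cE_2)$ is the algebra of functions on the derived scheme of maps $f\colon\cE_2\to\cE_1$. Multiplication by $\det f(y)$ defines maps $\cK_m\to\cK_{m+1}$. Inverting $\det f(y)$ gives the scheme of isomorphisms, which is the diagonal of $\Loc$. The counits $\cK_m\to\mathrm{id}$ are restriction to this open subscheme. Hence $\operatorname{colim}\cK_m\bL F=\bL F$, and
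\[ \Hom(\bL F,\bL F')=\lim_m\Hom(\cK_m\bL F,\bL F'). \]
In each degree, $\Hom(F,F')$ maps isomorphically to almost all terms of this tower. So it maps isomorphically to the limit.
\end{proof}

\section{Comparison with the representation variety}\label{sec:comp}

Put $A=\bL W$. This is an algebra in $\QCoh(\Loc)$, and $\bL F$ is an $A$-module for every $F\in\cC$. Let $N$ be the cone of the unit $\cO\to A$. For a semisimple $\sigma$, let $i\colon B\!\operatorname{Aut}(\sigma)\to\Loc$ be the closed embedding. The group $\operatorname{Aut}(\sigma)$ is reductive.

\begin{pro}\label{pro:dich}
If $i^*A\ne0$, then $N$ vanishes on the fibre over $\sigma$.
\end{pro}

\begin{proof}
Put $T=T_\sigma$, and let $u\colon T\to T\otimes A$ be the unit. Let $V$ be the vector bundle attached to a representation of $GL_n$. By adjunction,
\[ \Hom((V\otimes T)\star W,\,T\star W)=\Hom(V\otimes T,\,T\otimes A). \]
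By Theorem~\ref{thm:ff}, $\bL$ also identifies the left side with $\Hom(V\otimes T\otimes A,T\otimes A)$. So restriction along the unit is an isomorphism, and $\Hom(V\otimes T\otimes N,T\otimes A)=0$. The bundles $V$ generate $\QCoh(\Loc)$, so
\begin{equation}\label{eq:orth}
\Hom(\cF\otimes T\otimes N,\,T\otimes A)=0\qquad\text{for all }\cF\in\QCoh(\Loc).
\end{equation}

We first show that $i^*N=0$. Let $i^!$ be the right adjoint of $i_*$. If $i^!(T\otimes A)$ were zero, no coherent complex supported at $\sigma$ would map to $T\otimes A$. Testing with the complexes $V\otimes T_\sigma'^{\,\vee}$ would give $T'_\sigma\otimes T\otimes A=0$, contrary to $i^*A\ne0$.

So $i^!(T\otimes A)\ne0$. Take $\cF=i_*U$ in \eqref{eq:orth}, with $U$ any representation of $\operatorname{Aut}(\sigma)$. Since these representations are semisimple, we get $i^*(T\otimes N)=0$. Hence $i^*N=0$.

Next, let $I$ be the ideal of $\sigma$, and let $\cF$ be a coherent sheaf supported on the fibre. The sheaf $\bigcap I^m\cF$ vanishes near $\sigma$ by Krull's theorem. It is therefore zero, as $\sigma$ is the only closed point of the fibre. Each space $\Gamma(\Loc,V\otimes\cF)$ is finite-dimensional, so $\cF=\lim\cF/I^m\cF$ in $\QCoh(\Loc)$.

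Since $i^*N=0$, this gives $\Hom(T\otimes N,\cF)=0$. Applying this to the cohomology sheaves of $T$ gives $\Hom(T\otimes N,T)=0$ in all degrees. So $u$ has a retraction $v$. The endomorphism $1-uv$ of $T\otimes A$ vanishes on $u$, so it factors through $T\otimes N$. It is zero by \eqref{eq:orth}. Thus $u$ is an isomorphism and $T\otimes N=0$.
\end{proof}

\begin{pro}\label{pro:red}
Suppose that Theorem~\ref{thm:main} holds in ranks less than $n$. Then $i^*A\ne0$ for every reducible semisimple $\sigma$.
\end{pro}

\begin{proof}
Put $T'=T'_\sigma$, and let $d$ be its degree as an averaging operator. It suffices to find a constructible $G$ of bounded support with $T'G\ne0$. For then $\bL(T'G)\ne0$ by Theorem~\ref{thm:ff}(1), and this is an $A$-module supported at $\sigma$ by Corollary~\ref{cor:T}.

Write $\sigma=\sigma_1\oplus(\sigma_2\otimes\ori^r)$, where $\sigma_1$ has rank $r$ and $0<r<n$. Let
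\[ \iota\colon\Loc_r\times\Loc_{n-r}\to\Loc,\qquad(\cE_1,\cE_2)\mapsto\cE_1\oplus(\cE_2\otimes\ori^r). \]
By hypothesis, the sheaves $G_l=(V_l\otimes T'_{\sigma_l})\star W$ in the two smaller ranks satisfy $\bL G_l=V_l\otimes T'_{\sigma_l}$. The sheaves $H^0T'$ and $H^0T'_{\sigma_l}$ have nonzero fibres at $\sigma$ and $\sigma_l$. So we can choose irreducible representations $V_l$ such that
\begin{equation}\label{eq:nonzero}
\Gamma\big(\Loc_r\times\Loc_{n-r},\ \iota^*H^0T'\otimes(H^0\bL G_1\boxtimes H^0\bL G_2)\big)\ne0.
\end{equation}
The degrees of $G_1$ and $G_2$ are then $b$ and $d-b$ for some $b$.

Let $k$ be very large. The bundles $M_1(ky)\oplus M_2$, with $M_1$ and $M_2$ in fixed open substacks of finite type containing the supports, form a locally closed substack of $\Bun$. Let $G$ be the extension by zero of $G_1\boxtimes G_2$ from this substack. Evaluate $H^dG$ on $M_1(ky)\oplus M_2$ with $M_1,M_2$ of degree $0$, and apply $\coef\boxtimes\coef$. We obtain a complex $\cV$ on $\Sig^d$.

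Since $k$ is large, every chain that contributes preserves the destabilizing subbundle. Each step modifies either the subbundle or the quotient, and in the second case it has an extra parameter in $\bC^r$. So, up to shift, $\cV$ is filtered by the locally constant complexes
\[ \coef(H^JG_1)\boxtimes\big(\coef(H^{J^c}G_2)\otimes(\ori^r)^{\boxtimes J^c}\big),\qquad J\subset\{1,\dots,d\},\quad|J|=b. \]
Over distinct points, $\cV$ is their direct sum and $S_d$ permutes the summands. This determines the top cohomology sheaf of $\cV$ as an equivariant local system.

Averaging $\cV$ as in the definition of $T'$ is right exact. The top cohomology of the result is therefore the space \eqref{eq:nonzero}. Hence $T'G\ne0$.
\end{proof}

We now prove Theorem~\ref{thm:main}.

\begin{proof}
We show that $i^*A\ne0$ for every semisimple $\sigma$, over every algebraically closed extension of $\kk$. By Proposition~\ref{pro:dich}, all geometric fibres of $N$ then vanish, so $N=0$.

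We use induction on $n$. Let $n=1$. For large $d$, the fibres of $\Sig^{(d)}\to\Bun_1^d$ are simply connected. So the symmetric powers of $\sigma$ descend to a local system on $\Bun_1$. This is an eigensheaf with $\coef\ne0$, and hence $i^*A\ne0$.

Let $n>1$. Proposition~\ref{pro:red} deals with reducible $\sigma$. Let $Z$ be an irreducible component of $\Loc$ whose generic point $\xi$ is an irreducible local system. We claim that $A$ has nonzero fibre at $\xi$.

If not, then $\End(W)$ vanishes after localizing at the image of $\xi$ in the representation variety. So some $f\in\Gamma(\Loc,\cO)$ with $f(\xi)\ne0$ acts by zero on $W$, and hence on $A$. By subsection~\ref{sec:setup}, $Z$ contains a reducible semisimple point $\sigma$, with ideal $I$. Propositions~\ref{pro:dich} and \ref{pro:red} give $A\otimes\cO/I^m=\cO/I^m$ for all $m$. Thus $f\in\bigcap I^m$, so $f$ vanishes near $\sigma$ and therefore at $\xi$. This contradiction proves the claim.

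Now let $E$ range over the irreducible representations in $Z$. The extension $X_1$ of Corollary~\ref{cor:T} varies algebraically with $E$, because $\Ext^1(B,E)$ has constant dimension. The exponent $e$ can be chosen independently of $E$. Choose $m$ so that $\delta^{-m}\otimes T'_E$ has central weight zero. The complexes
\[ \coef(\delta^{-m}\star T'_E\cP)=\RG(\Loc,\delta^{-m}\otimes T'_E\otimes A) \]
are the fibres of a perfect complex on the parameter space. Indeed, the left side is the compactly supported cohomology of a fixed semialgebraic stack, with finitely many strata and coefficients algebraic in $E$.

The right side is nonzero exactly when $A$ has nonzero fibre at $E$. This holds at the generic point, and the support of a perfect complex is closed. So it holds for every $E$.

We have shown that $\cO\cong\bL W$. Thus $\bL(\cF\star W)=\cF$ for all $\cF$, which proves (1). Part (2) follows from $\End(W)=\RG(\Loc,\cO)$, since $GL_n$ is reductive. For (3), regard a local system $E$ as a map $E\colon\operatorname{Spec}\kk\to\Loc$. Then $(E_*\kk)\star W$ is an eigensheaf with eigenvalue $E$, and its first Whittaker coefficient is $\RG(\Loc,E_*\kk)=\kk$.
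\end{proof}

\begin{thebibliography}{HWW}

\bibitem[BC]{BC} V.~V.~Benyash-Krivets and V.~I.~Chernousov, Representation varieties of the fundamental groups of compact non-orientable surfaces, Sb. Math. 188 (1997).

\bibitem[Be]{Be} D.~Beraldo, On the extended Whittaker category, Selecta Math. 25 (2019).

\bibitem[BN]{BN} D.~Ben-Zvi and D.~Nadler, Betti geometric Langlands, arXiv:1606.08523.

\bibitem[Br]{Br} T.~Braden, Hyperbolic localization of intersection cohomology, Transform. Groups 8 (2003).

\bibitem[Ch]{Ch} T.-H.~Chen, Geometric Langlands on the twistor $\mathbb P^1$ and relative derived Satake, arXiv:2612.00877.

\bibitem[DG]{DG} V.~Drinfeld and D.~Gaitsgory, Geometric constant term functor(s), Selecta Math. 22 (2016).

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, On the geometric Langlands conjecture, arXiv:math/0012255.

\bibitem[FR]{FR} J.~F{\ae}rgeman and S.~Raskin, Non-vanishing of geometric Whittaker coefficients for reductive groups, arXiv:2207.02955.

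\bibitem[FS]{FS} L.~Fargues and P.~Scholze, Geometrization of the local Langlands correspondence, arXiv:2102.13459.

\bibitem[Ga]{Ga} D.~Gaitsgory, On a vanishing conjecture appearing in the geometric Langlands correspondence, arXiv:math/0204081.

\bibitem[GR]{GR} D.~Gaitsgory, S.~Raskin et al., Proof of the geometric Langlands conjecture I--V, arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670, 2409.09856.

\bibitem[HWW]{HWW} N.-K.~Ho, G.~Wilkin and S.~Wu, Hitchin's equations on a nonorientable manifold, arXiv:1211.0746.

\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, Sheaves on manifolds, Springer, 1990.

\bibitem[KW]{KW} A.~Kapustin and E.~Witten, Electric-magnetic duality and the geometric Langlands program, Commun. Number Theory Phys. 1 (2007).

\bibitem[La]{La1} G.~Laumon, Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions, Duke Math. J. 54 (1987).

\bibitem[LR]{LR} E.~Letellier and F.~Rodriguez-Villegas, $E$-series of character varieties of non-orientable surfaces, arXiv:2008.13435.

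\bibitem[Ly]{Ly} S.~Lysenko, Local geometrized Rankin--Selberg method for $GL(n)$, Duke Math. J. 111 (2002).

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, Geometric Langlands duality and representations of algebraic groups over commutative rings, Ann. of Math. 166 (2007).

\bibitem[NP]{NP} B.~C.~Ng\^o and P.~Polo, R\'esolutions de Demazure affines et formule de Casselman--Shalika g\'eom\'etrique, J. Algebraic Geom. 10 (2001).

\bibitem[NT]{NT} D.~Nadler and J.~Taylor, The Whittaker functional is a shifted microstalk, arXiv:2206.09216.

\bibitem[NY]{NY} D.~Nadler and Z.~Yun, Spectral action in Betti geometric Langlands, arXiv:1611.04078.

\bibitem[RS]{RS} M.~Robalo and P.~Schapira, A lemma for microlocal sheaf theory in the $\infty$-categorical setting, Publ. Res. Inst. Math. Sci. 54 (2018).

\bibitem[Wu]{Wu} S.~Wu, Non-orientable surfaces and electric-magnetic duality, J. High Energy Phys. 10 (2018).

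\end{thebibliography}

\end{document}
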